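\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\iv}{^{-1}}
\newcommand{\fl}{^\flat}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\widetilde}
\newcommand{\ovl}{\overline}
\newcommand{\im}{\operatorname{im}}
\newcommand{\cost}{\operatorname{cost}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{A Toeplitz + Hankel operator without invariant subspaces}
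\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct scalar functions $\phi,\psi\in L^\infty(\T)$ for which
$T(\phi)+H(\psi)$ has no nontrivial closed invariant subspace in $H^2(\T)$.
The construction combines the asymmetric factorization of Basor and Ehrhardt
with an averaging argument from the recent solution of the invariant
subspace problem.
\end{abstract}

\section{Introduction}

Let $P$ be the Riesz projection of $L^2(\T)$ onto the Hardy space $H^2(\T)$,
and let $(Jf)(t)=t\iv f(t\iv)$. For $\phi,\psi\in L^\infty(\T)$ we consider
the Toeplitz + Hankel operator
\begin{equation}\label{TH}
T(\phi)+H(\psi):f\mapsto P(\phi f)+P(\psi Jf),\qquad f\in H^2(\T).
\end{equation}
Its matrix is $(\phi_{j-k}+\psi_{j+k+1})_{j,k\ge0}$.

The invertibility of such operators is governed by factorization. Basor and
Ehrhardt \cite{BE} proved that $M(\phi)=T(\phi)+H(\phi)$ is invertible exactly
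when $\phi$ has an asymmetric factorization $\phi=\phi_-\phi_0$, in which
$\phi_-$ is analytic outside the disc and $\phi_0$ is even. For unrelated
symbols see \cite{E}. Factorization yields formulas for the resolvent, and it
is natural to ask whether these lead to a spectral decomposition, or at least
to one invariant subspace. For Toeplitz operators, sufficient conditions were
obtained by Peller \cite{Pe} from resolvent estimates, and more recently by
M\"uller and Tomilov \cite{MT}. We show that for the class (\ref{TH}) the
answer is negative.

\begin{theorem}\label{main}
There exist $\phi,\psi\in L^\infty(\T)$ such that the only closed invariant
subspaces of $T(\phi)+H(\psi)$ are $\{0\}$ and $H^2(\T)$. Moreover, every
operator $T(\varphi)+H(\omega)$ with $\varphi,\omega\in L^\infty(\T)$ and
$\varphi(t)=\varphi(t\iv)$ lies in the strong closure of the set of these
examples.
\end{theorem}

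The Cayley transform gives a scalar Wiener--Hopf + Hankel operator on
$L^2(\R_+)$ with the same property. Also, the commutator of (\ref{TH}) with
$T(t+t\iv)$ is supported in the first row and column. Thus an operator without
invariant subspaces can commute with the free Jacobi matrix up to rank two.

The first Hilbert space operator without invariant subspaces was found very
recently \cite{Cl}; see the accounts of Badea \cite{Ba} and Tao \cite{Ta}. We
do not use that result, but we borrow its main idea. The operator is doubled
again and again, the old space is placed diagonally between the two copies,
and polynomials act independently on the copies, so that lower bounds for
$|(p(A)v,w)|$ survive by averaging \cite[Section 2]{Ba}. Proposition
\ref{double}(c) and the final passage to the limit are versions of this
argument.

The other half of \cite{Cl} couples nilpotent matrices by specially designed
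perturbations. These are not available in the class (\ref{TH}), where one
also has to cope with continuous spectrum. Our substitute is Proposition
\ref{insert}. It produces eigenvectors of an operator and of its transpose
which approximate two analytic families with prescribed spans. Since a product
of nonzero analytic functions is nonzero, the two families couple any two
vectors on which they do not vanish. They can be prescribed independently
because their ratio is the asymmetric factor $\phi_-$, which is very small or
very large near a jump of the symbol.

We treat only $H^2(\T)$, and we do not settle the problem for the subclasses
$T(\phi)$, $H(\psi)$ or $M(\phi)$.

\section{Basic properties of a class of Toeplitz + Hankel operators}

The substitution $t=(i-\xi)/(i+\xi)$, followed by multiplication by a constant
times $(\xi+i)\iv$, carries $H^2(\T)$ to the Hardy space of the upper
half-plane and $J$ to the reflection $\xi\mapsto-\xi$. The operator
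$2^{-1/2}(I+J)$ maps this Hardy space unitarily onto the even functions, and
$M(\phi)$ becomes $f\mapsto(I+J)P(\phi f)$; cf.~\cite[Proposition 2.4]{BE}.
With $x=\xi^2$ we arrive at the space
$$\cH=L^2(\R_+,\mu),\qquad d\mu=x^{-1/2}dx.$$
We use the \emph{bilinear} form $(u,v)=\int uv\,d\mu$, write $A^t$ for the
transpose, and put $(f\otimes g)u=(u,g)f$. Let
$$(\cC u)(z)=\frac1{2\pi i}\int_0^\infty\frac{u(x)\,dx}{x-z},\qquad
k_z(x)=\frac1{x-z},\qquad z\notin[0,\infty),$$
and let $\cC_+u$ be the boundary value from above. If $\phi=a(\xi^2)$ for
$\xi<0$ and $\phi=(a+b)(\xi^2)$ for $\xi>0$, then $M(\phi)$ becomes
$a+\cC_+b$. The Hankel operators of rank one become the multiples of
$k_z\otimes k_z$.

Let $\cA$ be the set of Toeplitz + Hankel operators
$$A=M+\sum_{j=1}^d\gamma_j\,k_j\otimes k_j,\qquad M=a+\cC_+b,\qquad k_j=k_{z_j},$$
with $d\ge0$, distinct $z_j$ and nonzero $\gamma_j$, such that:
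\begin{itemize}
\item[(A1)] $a$ and $b$ are step functions with compact support in
$(0,\infty)$. The support $X$ of $b$ is a finite union of disjoint closed
intervals; $b$ is constant on each of them and $a$ is constant near each of
them.
\item[(A2)] The set $\Sigma(A)=\bigcup_x[a(x),a(x)+b(x)]$ has connected
complement. It consists of finitely many points and of the finitely many
\emph{segments} of $A$, which come from $x\in X$.
\item[(A3)] The principal logarithm $L_\la=\log\frac{a+b-\la}{a-\la}$ satisfies
$\int L_\la\,dx/x=0$ for $\la\notin\Sigma(A)$.
\end{itemize}

For $\la$ off the segments put $G_\la=\exp(-\cC L_\la)$. On $\R_+$ we always
take the boundary value from above. The asymmetric factors of $\phi-\la$ are
$G_\la(\xi^2)$, with $\xi$ in the lower half-plane, and $(a-\la)/G_\la$. We
identify $r\in\C^d$ with the function $\sum r_jk_j$ and define, for
$\la\notin\Sigma(A)$,
\begin{equation}\label{D}
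D(\la)_{jk}=\delta_{jk}\frac{G_\la(z_j)}{\gamma_j}
+\int\frac{G_\la k_jk_k}{a-\la}\,d\mu,
\end{equation}
$$f_\la[r]=\frac{G_\la r}{a-\la},\qquad g_\la[r]=(M^t-\la)\iv r.$$
The matrix $D(\la)$ is symmetric, and $g_\la[r]=r/(a-\la)$ outside $X$.

\begin{lemma}\label{res}
The essential spectrum of $A\in\cA$ is $\Sigma(A)$. For $\la\notin\Sigma(A)$,
\begin{gather}
(M-\la)\iv=(a-\la)\iv(I+\cK_\la),\qquad
\cK_\la u=-G_\la\,\cC_+\Big(\frac{bu}{(a+b-\la)G_\la}\Big),\label{Minv}\\
(M-\la)\frac{G_\la k_z}{a-\la}=G_\la(z)k_z,\label{Mk}\\
(A-\la)f_\la[r]=\sum_j\gamma_j(Dr)_jk_j,\qquad
(A^t-\la)g_\la[r]=\sum_j\frac{\gamma_j(Dr)_j}{G_\la(z_j)}k_j.\label{Af}
\end{gather}
If in addition $\det D(\la)\ne0$, then
\begin{equation}\label{Ainv}
(A-\la)\iv=(M-\la)\iv-\sum_{j,k}(D(\la)\iv)_{jk}\,f_\la[k_j]\otimes g_\la[k_k].
\end{equation}
\end{lemma}

\begin{proof}
By the Fredholm criterion for piecewise continuous symbols
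\cite[Theorem 7.2]{BE}, $M-\la$ is Fredholm if and only if
$\la\notin\Sigma(A)$. Its index is zero by (A2). At the endpoints of $X$ the
function $|G_\la|$ has power singularities with exponents in $(-1/2,1/2)$.
Hence $\cK_\la$ is bounded, by Khvedelidze's theorem on power weights
\cite{GK}. The boundary value of $G_\la$ from below is $e^{L_\la}G_\la$.
Comparing jumps, we find that $f=(a-\la)\iv(u+\cK_\la u)$ satisfies
$\cC_+(bf)=-\cK_\la u$, and that $f=G_\la k_z/(a-\la)$ satisfies
$\cC_+(bf)=(G_\la(z)-G_\la)k_z$. This proves (\ref{Minv}) and (\ref{Mk}).
Formulas (\ref{Af}) follow from (\ref{Mk}), and (\ref{Ainv}) is checked by
applying $A-\la$.
\end{proof}

Thus $\sigma(A)$ consists of $\Sigma(A)$ and of the zeros of $\det D$, which we
call \emph{discrete} eigenvalues. In particular $\sigma(A)$ has no interior
and has connected complement. If $\la$ is a simple zero and $D(\la)r=0$,
$r\neq0$, then by (\ref{Ainv}) the spectral idempotent at $\la$ is
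\begin{equation}\label{idem}
E_\la=\frac{f_\la[r]\otimes g_\la[r]}{r^tD'(\la)r}.
\end{equation}
We call such an eigenvalue \emph{regular} if, in addition,
$r(0)\int f_\la[r]\,d\mu\ne0$.

\begin{lemma}\label{generic}
Fix $a$, $b$ and the $z_j$. For almost all $(\gamma_j)\in\C^d$ every discrete
eigenvalue is regular.
\end{lemma}

\begin{proof}
For a nonempty $S\subseteq\{1,\dots,d\}$ consider the pairs $(\la,[r])$, where
$\la\notin\Sigma(A)$ and $r$ has support exactly $S$ and is taken up to a scalar.
They form a connected complex manifold of dimension $|S|$. The equations
$(Dr)_j=0$, $j\in S$, determine $(\gamma_j\iv)_{j\in S}$ and thus define a
holomorphic map of this manifold into $\C^S$. It takes proper analytic subsets
to null sets. As $\la\to\infty$,
$$-\la D_{jk}\to\int k_jk_k\,d\mu\ne0\quad(j\ne k),\qquad
-\la\int f_\la[k_j]\,d\mu\to\int k_j\,d\mu\ne0.$$
Hence each of the equations $(Dr)_k=0$ with $k\notin S$, and
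$r(0)\int f_\la[r]\,d\mu=0$, defines a proper analytic subset. So for almost
all $\gamma$ every null vector has full support and satisfies the required
inequality. In particular the kernels are one-dimensional. If $r^tD'r=0$, then
$Dr'+D'r=0$ for some $r'$, and $(\la,[r])$ is a critical point of the map. By
Sard's theorem this does not occur for almost all $\gamma$, and then the zeros
of $\det D$ are simple.
\end{proof}

The values of $a$ give eigenvalues of infinite multiplicity. The next lemma
will allow us to discard them.

\begin{lemma}\label{flat}
Let $A\in\cA$, and let $V$ be an open set which contains neither $0$ nor a
point of a segment of $A$. Let $K\subset\cH$ be a finite-dimensional subspace
and $\eps>0$. There is $B\in\cA$ with the same segments and $\|B-A\|<\eps$ such
that the points of $\Sigma(B)\cap V$ are isolated in $\sigma(B)$, and the sum
$E$ of their spectral idempotents satisfies $\|I-E\|<1+\eps$ and
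$\|E|_K\|<\eps$.
\end{lemma}

\begin{proof}
The set where $a\in V$ has compact closure in $(0,\infty)\setminus X$. Fix a
small $\delta>0$. Change $a$ slightly on this set, so that each value
$\zeta\in V$ is taken on a single interval, so short that on it a constant
multiple of $G_\zeta$ is within $\delta$ of $1$. Let $\chi_\zeta$ be the
characteristic function of this interval. Next add terms
$\gamma k_z\otimes k_z$ with tiny $\gamma$, so that the span $F$ of all the
$k_j$ is closed under conjugation. This defines $B$. Neither change affects
$G_\la$ or $\cK_\la$.

As $\la\to\zeta$, the matrix $(\zeta-\la)D(\la)$ tends to
$(\int\chi_\zeta G_\zeta k_jk_k\,d\mu)$. The limit is invertible, because
$\int\chi_\zeta G_\zeta|u|^2d\mu\ne0$ for $0\ne u\in F$. By (\ref{Minv}) and
(\ref{Ainv}) the resolvent of $B$ has a simple pole at $\zeta$, with idempotent
$(I-R_\zeta)\chi_\zeta(I+\cK_\zeta)$. Here $R_\zeta$ projects $\chi_\zeta\cH$
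onto $\chi_\zeta G_\zeta F$ along the orthogonal complement of $\chi_\zeta F$.
It is within $2\delta$ of the orthogonal projection onto $\chi_\zeta F$. The
operator $\cK=\sum\chi_\zeta\cK_\zeta$ does not depend on $F$, and its
Hilbert--Schmidt norm is bounded independently of $\delta$. Therefore
$E=\Pi(I+\cK)+O(\delta)$, where $\Pi$ is an orthogonal projection annihilating
$F$. The $k_z$ span a dense subspace, so we can choose $F$ with $\|\Pi\cK\|$
and $\|\Pi|_K\|$ less than $\delta$.
\end{proof}

\section{Linking families and insertions}

Let $K\ne\{0\}$ be a finite-dimensional subspace of $\cH$ and let
$0<\kappa\le1$. Let $Q$ be a finite set of functions holomorphic near
$\sigma(B)$, with $0\in Q$. We say that $Q$ \emph{links $K$ at level $\kappa$}
for the operator $B$ if $\|q(B)\|<1$ for $q\in Q$ and
\begin{equation}\label{link}
\inf\Big\{\max_{q\in Q}\Re(q(B)v,w)+\kappa\|v-v_0\|^2+\kappa\|w-w_0\|^2\Big\}
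>\frac\kappa{32}.
\end{equation}
The infimum is over all $v,w\in\cH$ and all unit vectors $v_0,w_0\in K$. Only
$\|v\|,\|w\|\le2$ matter, so the property survives small changes of the
operators $q(B)$ in norm.

A function $q$ holomorphic near $\sigma(A)$ is \emph{localized} for $A\in\cA$
if it vanishes near $\Sigma(A)$. Then $q(A)$ has finite rank. We call $A$
\emph{$(K,\kappa)$-linked} if $K$ is linked at level $\kappa$ by localized
functions which satisfy $|q|<\kappa$ on $\sigma(A)$.

Our perturbations will not be small in norm, and we need a weaker notion of
closeness. Let $V\subseteq\C$ be open. Consider the following conditions on an
operator $B$. In each of them $U\supseteq V$ is open, the functions are
holomorphic on $U$, and $\sigma(B)\subset U$ is part of the condition.
\begin{itemize}
\item[(N1)] $\|q(B)-F\|<\eps$, where $F$ is compact and $|q|<\eps$ on $V$.
\item[(N2)] $\|(q(B)-F)|_K\|<\eps$, where $F$ is bounded and $\dim K<\infty$.
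\item[(N3)] $Q$ links $K$ at level $\kappa$ for $B$, where $|q|<\kappa$ on $V$
for $q\in Q$.
\end{itemize}
A set defined by finitely many such conditions is called a
\emph{$V$-neighbourhood} of each of its elements. It is open in norm, and it
is also a $V'$-neighbourhood for every open $V'\subseteq V$.

A compact set $Z$ is a \emph{spectral set} for $C$ if $\sigma(C)\subseteq Z$ and
$\|q(C)\|\le\max_Z|q|$ for all $q$ holomorphic near $Z$. A sequence $B_n$ is an
\emph{insertion into $A$ over $Z$} if
$$\Big\|B_n-\sum_{j=0}^m\chi_n^jC_n^j\chi_n^j\Big\|\to0,\qquad
\|C_n^j\chi_n^j-\chi_n^jC_n^j\|\to0.$$
Here the $\chi_n^j$ are characteristic functions with sum $1$, $\chi_n^0\to I$
strongly, $C_n^0=A$, and $Z$ is a spectral set for $C_n^j$, $j\ge1$.

\begin{lemma}\label{stable}
Let $B_n$ be an insertion into $A$ over $Z$, and let $q$ be holomorphic near
$\sigma(A)\cup Z$. Then $q(B_n)\to q(A)$ and $q(B_n)^t\to q(A)^t$ strongly. The
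convergence is in norm if $q(A)$ is compact and $q=0$ on $Z$. If $Z\subset V$,
then every $V$-neighbourhood of $A$ contains $B_n$ for large $n$.
\end{lemma}

\begin{proof}
For $\la$ outside a neighbourhood of $\sigma(A)\cup Z$, the operators
$\sum\chi_n^j(C_n^j-\la)\iv\chi_n^j$ are uniformly bounded and invert $B_n-\la$
up to $o(1)$. Hence $\sigma(B_n)$ eventually lies in that neighbourhood, and
$$q(B_n)=\chi_n^0q(A)\chi_n^0+(1-\chi_n^0)R_n(1-\chi_n^0)+o(1),\qquad
\|R_n\|\le\max_Z|q|.$$
This gives everything except the persistence of (\ref{link}). Write
$v'=\chi_n^0v$, $v''=v-v'$, and likewise for $w$. Then
$\|v-v_0\|^2=\|v'-v_0\|^2+\|v''\|^2+o(1)$ uniformly, while
$|(R_nv'',w'')|\le\kappa\|v''\|^2+\kappa\|w''\|^2$. It remains to apply
(\ref{link}) for $A$ to $v'$ and $w'$.
\end{proof}

\section{The doubling of an operator}

The dilations $(U_Rf)(x)=R^{-1/4}f(x/R)$ are unitary, commute with $\cC_+$, and
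tend weakly to zero as $R\to\infty$. For $A\in\cA$ put
$$A_R=A+U_RAU_R\iv,\qquad \iota_\pm=(I\pm U_R)/\sqrt2.$$
For large $R$ we have $A_R\in\cA$ and $\Sigma(A_R)=\Sigma(A)$.

\begin{proposition}\label{double}
Let $S$ be a finite set of regular eigenvalues of $A\in\cA$. The following hold
as $R\to\infty$.
\begin{itemize}
\item[(a)] Every neighbourhood of $\sigma(A)$ eventually contains
$\sigma(A_R)$. For every polynomial $p$ we have $p(A_R)\to p(A)$ strongly and
$\limsup\|p(A_R)\|\le\|p(A)\|$.
\item[(b)] Each $\la\in S$ splits into two distinct simple eigenvalues
$\la^\pm$ of $A_R$, whose idempotents are $\iota_\pm E_\la\iota_\pm^t+o(1)$.
\item[(c)] Let $Q$ link $K$ at level $\kappa$ for $A$, and let its members
vanish near $\sigma(A)\setminus S$. For each pair $q_+,q_-\in Q$ form the
function equal to $q_\pm(\la)$ near $\la^\pm$, $\la\in S$, and to zero near the
rest of $\sigma(A_R)$. For large $R$ these functions link $K$ at level $\kappa$
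for $A_R$.
\end{itemize}
\end{proposition}

\begin{proof}
(a): Let $\chi$ be the characteristic function of $(0,\sqrt R)$. Then
$A-\chi A\chi\to0$ in norm, and the same holds for $U_RAU_R\iv$ with $1-\chi$.
As in Lemma \ref{stable}, for $q$ holomorphic near $\sigma(A)$,
\begin{equation}\label{split}
q(A_R)=\chi q(A)\chi+(1-\chi)U_Rq(A)U_R\iv(1-\chi)+o(1).
\end{equation}

(b): We compute the matrix (\ref{D}) of $A_R$ in the basis $k_j$, $U_Rk_j$. Put
$w=G_\la/(a-\la)$. For $A_R$, the functions $G_\la$ and $w$ are replaced by
$G_\la(z)G_\la(z/R)$ and $-\la w(x)w(x/R)$. By (A3), both $G_\la$ and $-\la w$
are $1+O(x)$ at $0$ and $1+O(1/x)$ at $\infty$. Consequently both diagonal
blocks are $D(\la)+O(R^{-1/2})$, and the entry belonging to $k_j$ and $U_Rk_k$
is
$$R^{-1/4}\Big(k_k(0)\int wk_j\,d\mu+o(1)\Big).$$
Let $\la_0\in S$ have null vector $r$. Put $f=f_{\la_0}[r]$, $g=g_{\la_0}[r]$,
$\alpha=r^tD'(\la_0)r$ and $\beta=r(0)\int f\,d\mu$. Both numbers are nonzero.
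For $\la=\la_0+R^{-1/4}\zeta$ the Schur complement of the matrix on the span of
$(r,0)$ and $(0,r)$ is
$$R^{-1/4}\left[\begin{pmatrix}\alpha\zeta&\beta\\ \beta&\alpha\zeta
\end{pmatrix}+o(1)\right],$$
locally uniformly in $\zeta$. So there are two simple zeros $\la^\pm$, with null
vectors $(r,\pm r)+o(1)$. The corresponding eigenvectors of $A_R$ are
$f\pm U_Rf+o(1)$ by their explicit form. Those of $A_R^t$ are $g\pm U_Rg+o(1)$,
by (\ref{split}) applied to $M$. Now use (\ref{idem}).

(c): The new function $q$ satisfies
$q(A_R)=\sum_\pm\iota_\pm q_\pm(A)\iota_\pm^t+o(1)$. Let $F$ be a
finite-dimensional subspace, closed under conjugation, which contains $K$ and
the images of $E_\la$ and $E_\la^t$, $\la\in S$. On $F$ the maps $\iota_\pm$
are asymptotically isometries with orthogonal images, so $\|q(A_R)\|<1$ for
large $R$. Let $\Pi$ be the orthogonal projection onto $F$, put
$v_\pm=\Pi v\pm\Pi U_R\iv v$, and define $w_\pm$ likewise. Uniformly for
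bounded $v,w$,
\begin{gather*}
(q(A_R)v,w)=\frac12\sum_\pm(q_\pm(A)v_\pm,w_\pm)+o(1),\\
\frac12\sum_\pm\|v_\pm-v_0\|^2\le\|v-v_0\|^2+o(1).
\end{gather*}
Since $q_+$ and $q_-$ can be chosen independently, we obtain (\ref{link}) for
$A_R$ by averaging two instances of (\ref{link}) for $A$.
\end{proof}

\section{A model with an open set of eigenvalues}\label{model}

In this section we work on the real line with Lebesgue measure. Let
$$\vartheta(y)=c+\sum_j\rho_jk_j\fl(y),\qquad k_j\fl(y)=\frac1{y-z_j\fl},\qquad
\gamma_j\fl=-\frac{\rho_j}{2\pi i}\ne0.$$
We assume that the poles are distinct and lie in the upper half-plane, and that
$\vartheta$ is univalent near the closed lower half-plane, including $\infty$.
Let $\Omega_2$ be the image of the open lower half-plane. We fix smooth Jordan
domains $\Omega_0\Subset\Omega_1\Subset\Omega_2$ and a point
$e\notin\ovl{\Omega_2}$. We also fix finitely many smooth Jordan domains with
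disjoint closures in $\Omega_0$. They are divided into two groups, with unions
$\Delta_+$ and $\Delta_-$, and $\Delta=\Delta_+\cup\Delta_-$.

\begin{lemma}\label{loop}
The set $\ovl{\Omega_2}$ is a spectral set for
$A\fl=\vartheta+\sum\gamma_j\fl k_j\fl\otimes k_j\fl$ on $L^2(\R)$. If
$\la=\vartheta(\omega)$ with $\omega$ in the lower half-plane, then
$\ker(A\fl-\la)$ is spanned by $(y-\omega)\iv$.
\end{lemma}

\begin{proof}
On the Hardy space of the lower half-plane, $A\fl$ is multiplication by
$\vartheta$. On that of the upper half-plane it is
$f\mapsto\vartheta f-\sum\rho_jf(z_j\fl)k_j\fl$, which is the adjoint of
multiplication by $\ovl\vartheta$. Both assertions follow.
\end{proof}

We now put two small jumps into the model. For small $\ell>0$ let $a\fl=e$ on
$[0,5\ell]$ and $a\fl=\vartheta$ elsewhere. Let $b\fl$ equal $b_1=\ell$ on
$[\ell,2\ell]$, $b_2=\ell\exp(\pi i/4)$ on $[3\ell,4\ell]$, and $0$ elsewhere.
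The corresponding factor is
\begin{equation}\label{Gflat}
G_\la\fl(y)=\Big(\frac{y-\ell}{y-2\ell}\Big)^{\beta_1}
\Big(\frac{y-3\ell}{y-4\ell}\Big)^{\beta_2},\qquad
\beta_j=\frac1{2\pi i}\log\Big(1+\frac{b_j}{e-\la}\Big).
\end{equation}
For a function $w(y,\la)$, which takes the place of $(a\fl-\la)\iv$, put
$$D\fl[w]_{jk}=\delta_{jk}\frac{G_\la\fl(z_j\fl)}{\gamma_j\fl}
+\int G_\la\fl\,w\,k_j\fl k_k\fl\,dy.$$
As before a vector $r$ is identified with $\sum r_jk_j\fl$. Let
$\one=(1,\dots,1)^t$.

\begin{lemma}\label{base}
There is an interval $Y_0\subset[-2,-1]$ with the following property. For small
$\ell$ there are a function $\tau\fl(\la)=O(\ell)$ and a vector $r_\la\fl$, both
holomorphic near $\ovl{\Omega_1}$, such that
$w\fl=(a\fl-\la)\iv+\tau\fl\chi_{Y_0}$ satisfies
$$D\fl[w\fl]r_\la\fl=0,\qquad\one^tr_\la\fl=1,\qquad
\det\begin{pmatrix}D\fl[w\fl]&\one\\ \one^t&0\end{pmatrix}\ne0,\qquad
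\int_{Y_0}G_\la\fl(r_\la\fl)^2dy\ne0.$$
Moreover, uniformly on $\ovl{\Omega_1}$,
$$\epsilon\fl(\la):=\int\Big((c-\la)G_\la\fl w\fl r_\la\fl-\frac1{y+i}\Big)dy\to0
\qquad(\ell\to0).$$
\end{lemma}

\begin{proof}
For $\ell=0$ and $\tau=0$, Lemma \ref{loop} shows that the kernel of $D\fl$ is
spanned by
$$r(y)=\frac{\vartheta(y)-\la}{(c-\la)(y-\omega)}.$$
Here $\one^tr=\lim_{y\to\infty}yr(y)=1$. Since $D\fl$ is symmetric, the bordered
matrix is invertible. As $r$ has no real zeros, a short interval $Y_0$ satisfies
$\int_{Y_0}r^2dy\ne0$ for all $\la$ near $\ovl{\Omega_1}$.

For small $\ell$ and $\tau\in\C$, solve $D\fl r=\Phi\one$, $\one^tr=1$, with
$w=(a\fl-\la)\iv+\tau\chi_{Y_0}$. Then $\Phi=O(\ell)$ at $\tau=0$, and
$\partial\Phi/\partial\tau=\int_{Y_0}G_\la\fl r^2dy$. The implicit function
theorem gives a unique small zero $\tau\fl(\la)$ of $\Phi$. The integrand of
$\epsilon\fl$ is $O(y^{-2})$ at infinity uniformly in $\ell$, and it tends in
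$L^1$ to $(y-\omega)\iv-(y+i)\iv$, whose integral is zero.
\end{proof}

Fix a small $\ell$. Let $\cB$ be the Banach algebra of functions which are
H\"older continuous with exponent $1/2$ on $\ovl{\Omega_1}\setminus\Delta$ and
holomorphic in its interior. Let $Y_1,Y_2,\dots$ be finitely many compact
intervals in $(0,5\ell)\setminus\operatorname{supp}b\fl$; they may overlap. A
\emph{control} is a tuple $u=(\tau,\nu_1,\nu_2,\dots)$, where $\tau\in\cB$
extends holomorphically to $\Omega_1$ and the $\nu_j$ are \emph{nonnegative}
$1/2$-H\"older functions on $\partial\Delta$. Its norm is the sum of the
H\"older norms. Put
\begin{align*}
w_u(y,\la)&=\tau(\la)\chi_{Y_0}(y)+\sum_{j\ge1}\chi_{Y_j}(y)\int_{\partial\Delta}
\Big(\frac1{\zeta-\la}-\frac1{e-\la}\Big)\nu_j(\zeta)\,|d\zeta|,\\
(\cL u)(\la)&=\int G_\la\fl(r_\la\fl)^2w_u\,dy,\\
\cost(u)&=\sum_{j\ge1}\int_{Y_j}\Big(\int_{\partial\Delta_+}
|G_\zeta\fl r_\zeta\fl|^2\nu_j\,|d\zeta|
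+\int_{\partial\Delta_-}|r_\zeta\fl|^2\nu_j\,|d\zeta|\Big)dy.
\end{align*}
Both $\cL$ and the cost are additive. Later $\cL u$ will be the effect of $u$ on
the eigenvalue equation, and the cost will measure its effect on the
eigenvectors. The next lemma, in which the jumps are essential, says that the
first can be prescribed while the second stays small.

\begin{lemma}\label{control}
For every $\eta>0$ there are intervals $Y_j$ and a constant $C_\eta$ such that
every $F\in\cB$ equals $\cL u$ for a control with $\|u\|\le C_\eta\|F\|$ and
$\cost(u)\le\eta\|F\|$.
\end{lemma}

\begin{proof}
Let $\zeta_0\in\partial\Delta$. Since $\beta_2/\beta_1$ is close to
$\exp(\pi i/4)$, one of the two exponents at $\la=\zeta_0$ is neither real nor
purely imaginary. Let $y$ approach an endpoint of the corresponding interval
from outside. By (\ref{Gflat}), $|G\fl_{\zeta_0}(y)|$ tends to $0$ at one
endpoint and to $\infty$ at the other. At both endpoints the argument of
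$G\fl_{\zeta_0}$ is unbounded, while that of the nonzero rational function
$(r\fl_{\zeta_0})^2$ converges.

Let $\delta>0$ and $\omega\in\{1,i,-1,-i\}$. We can therefore find two short
intervals on which, for $\zeta$ near $\zeta_0$, the argument of
$G_\zeta\fl(r_\zeta\fl)^2/\omega$ is within $\pi/12$ of $\pi/4$ and of $-\pi/4$,
respectively. We can require on both intervals that $|G_\zeta\fl|<\delta$ if
$\zeta_0\in\partial\Delta_+$, and that $|G_\zeta\fl|>1/\delta$ if
$\zeta_0\in\partial\Delta_-$. Then $\omega$ is a combination of the integrals of
$G_\zeta\fl(r_\zeta\fl)^2$ over the two intervals, with positive coefficients
smooth in $\zeta$. The same combination of the integrals of the modulus is at
most $2$.

Write $\alpha_j(\la)=\int_{Y_j}G_\la\fl(r_\la\fl)^2dy$. A partition of unity
gives finitely many intervals $Y_j$ and smooth functions
$\theta_{j,\omega}\ge0$ on $\partial\Delta$ with
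$\sum_j\theta_{j,\omega}\alpha_j=\omega$ and
$$\sum_j\theta_{j,\omega}\int_{Y_j}|G_\zeta\fl r_\zeta\fl|^2dy\le2\delta
\ \text{ on }\partial\Delta_+,\qquad
\sum_j\theta_{j,\omega}\int_{Y_j}|r_\zeta\fl|^2dy\le2\delta
\ \text{ on }\partial\Delta_-.$$
By Cauchy's formula there is a H\"older function $h$ on $\partial\Delta$, with
$|h|=|F|/2\pi$, such that $F-\int h(\zeta)(\zeta-\la)\iv|d\zeta|$ extends
holomorphically to $\Omega_1$. Put
$$\nu_j=\sum_\omega\max\{\Re(\ovl\omega h),0\}\,\theta_{j,\omega}.$$
Then $\sum\alpha_j\nu_j=h$. The $\alpha_j$ are holomorphic near
$\ovl{\Omega_1}$, so $F-\cL(0,\nu)$ also extends holomorphically to $\Omega_1$.
Take $\tau=(F-\cL(0,\nu))/\alpha_0$. The norm estimate follows from Privalov's
theorem that the Cauchy integral is bounded in H\"older norms. The cost is at
most a fixed multiple of $\delta\|F\|$.
\end{proof}

\begin{lemma}\label{sweep}
There is a constant $C$ with the following property. Let
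$\zeta_0\in\partial\Omega_2$, and let $\tau$ be holomorphic in $\Omega_1$ with
$C\sup|\tau|\le1$. Then there is a probability measure $\varpi$ on
$\{\zeta_0\}\cup\partial\Omega_0$ with $\varpi(\partial\Omega_0)\le C\sup|\tau|$
and
$$\int\frac{d\varpi(\zeta)}{\zeta-\la}=\frac1{\zeta_0-\la}+\tau(\la),\qquad
\la\in\Omega_0.$$
\end{lemma}

\begin{proof}
Take the real part of a primitive of $\tau$ on $\ovl{\Omega_0}$ and extend it
continuously by a bounded harmonic function outside. Its Laplacian, multiplied
by $-1/2\pi$, is a real measure on $\partial\Omega_0$. This measure has total
mass zero, density $O(\sup|\tau|)$, and Cauchy transform $\tau$ in $\Omega_0$.
The harmonic measure of the exterior of $\Omega_0$ with pole $\zeta_0$ has Cauchy
transform $(\zeta_0-\la)\iv$ in $\Omega_0$, and its density is bounded below
uniformly in $\zeta_0$. Add $C\sup|\tau|$ times the second measure to the first,
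and put the remaining mass at $\zeta_0$.
\end{proof}

\section{The insertion of the model}

We use the following standard fact. If a compact set with connected complement
lies in a domain $V$, then it does not separate $V$, and it lies in a smooth
Jordan domain $\Omega\Subset V$.

\begin{proposition}\label{insert}
Let $V$ be the union of disjoint nonempty open sets $V_0$ and $V_1$, with $V_1$
connected, and let $\cN$ be a $V$-neighbourhood of $A\in\cA$. Suppose that
$\sigma(A)\cap V_1$ is the union of disjoint compact sets $\sigma_\pm$, with
spectral idempotents $E_\pm$. Let $\cF_+\subset\im E_+$ and
$\cF_-\subset\im E_-^t$ be finite sets. Assume that either
\begin{itemize}
\item[(I)] one of $\sigma_\pm$ is empty and $\cF_+\cup\cF_-$ is a single vector,
or
\item[(II)] $\sigma_\pm$ are nonempty finite sets of simple discrete
eigenvalues.
\end{itemize}
For every $\eps>0$ there are a domain $\Lambda$, a compact set
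$\Gamma\subset\Lambda$ and a constant $C\ge1$ with the following property. For
every finite $S\subset\Lambda$ and every $\delta>0$ there are $B\in\cA\cap\cN$
and holomorphic functions $f,g:\Lambda\to\cH$, bounded by $C$, such that:
\begin{itemize}
\item[(a)] $\Sigma(B)\subset\Sigma(A)\cup V$, and each segment of $B$ is a
segment of $A$ or lies in $V_0$.
\item[(b)] Each vector of $\cF_+$ is within $\eps$ of $\int f_\la\,d\varrho$ for
some measure $\varrho$ on $\Gamma$ of variation at most $C$. The same holds for
$\cF_-$ and $g$.
\item[(c)] For each $\la\in S$ there is a spectral idempotent $E$ of $B$, of
finite rank, with $\|f_\la-Ef_\la\|<\delta$ and $\|g_\la-E^tg_\la\|<\delta$. In
case {\rm(II)} moreover $\|\alpha E-f_\la\otimes g_\la\|<\delta$ for some
number $|\alpha|<\delta$.
\end{itemize}
\end{proposition}

It is important that $C$ does not depend on $S$ and $\delta$.

\begin{proof}
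\emph{Step 1: preparations.} Approximating a Riemann map by a rational
function, we choose the data of Section \ref{model} so that
$\ovl{\Omega_2}\subset V_1$, $\sigma_\pm\subset\Delta_\pm$ and
$e\in V_0\setminus\sigma(A)$. Let $\Gamma_\pm$ be contours in
$\Omega_0\setminus\ovl\Delta$ which surround only $\Delta_\pm$. Let
$\Gamma=\Gamma_+\cup\Gamma_-$, and let $\Lambda$ be a domain with
$\Gamma\subset\Lambda\Subset\Omega_0\setminus\ovl\Delta$.

Let $I_0$ be a short open interval away from $0$ and from the supports of $a$
and $b$. As $I_0$ shrinks to a point, $A+c\chi_{I_0}$ is an insertion into $A$
over $\{c\}$. By Lemma \ref{stable} we may replace $A$ by this operator, $E_\pm$
by its idempotents for $\Delta_\pm$, and $\cF_\pm$ by nearby vectors. Thus
$a=c$ on $I_0$ and $\sigma(A)\cap\ovl{\Omega_1}\subset\Delta$. In case (II) the
eigenvalues in $\Delta$ are still simple.

The vectors $(A-c)k_z$ and $(A^t-c)k_z$ extend continuously from the lower
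half-plane to $z\in I_0$. Indeed, $a-c$ and $b$ vanish on $I_0$, and the
remaining kernels are smooth there. Since $A-c$ is invertible on $\im E_\pm$,
the limits
$$u_x^+=\lim_{s\downarrow0}E_+k_{x-is},\qquad
u_x^-=\lim_{s\downarrow0}E_-^tk_{x-is}\qquad(x\in I_0)$$
exist in $\cH$ and are continuous in $x$. If $(u_x^+,v)=0$ on a subinterval,
then the holomorphic function $(k_z,E_+^tv)$ vanishes identically, and so
$E_+^tv=0$. Thus the $u_x^+$ from any subinterval span a dense subspace of
$\im E_+$. The same holds for $u_x^-$ and $\im E_-^t$. In case (II) it follows
that for some $x$ the vectors $u_x^\pm$ have nonzero components along all the
eigenvectors, and hence are cyclic in these spaces.

It therefore suffices to prove (b) for finitely many vectors of the form
\begin{equation}\label{targets}
p(A)\sum_{m=1}^n\xi_mu_{x_m}^+,\qquad p(A^t)\sum_{m=1}^n\xi_mu_{x_m}^-.
\end{equation}
Here $p$ is a polynomial, the distinct points $x_m\in I_0$ and the numbers
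$\xi_m\ne0$ are fixed, and $n=1$ in case (II).

\medskip
\emph{Step 2: the matrix of the enlarged operator.} We shall choose $\ell$,
then $\eta$, and then a scale $s>0$, all small. Take disjoint compact intervals
$I_m\subset I_0$ centred at $x_m$, and put $y_m=(x-x_m)/s$. On $I_m$ replace $a$
and $b$ by $a\fl(y_m)$ and $b\fl(y_m)$. Add the poles $x_m+sz_j\fl$ with the
coefficients $sx_m^{1/2}\gamma_j\fl$. The new basis functions are
$s\iv k_j\fl(y_m)$.

To restore (A3), fix $\theta$ so large that $\theta I_0$ lies to the right of
all the supports. If $X'$ is one of the $2n$ new intervals, with $b=b_j$ on it,
put $b=-b_j$ on $\theta X'$ and $a=e+b_j$ on a slightly larger interval. Denote
the resulting functions by $a_s,b_s$; the letters $a,b,X,G_\la,D,M$ keep
referring to $A$. The new factor is $G_\la\wt G_\la$, where
$$\wt G_\la(z)=\prod_m\frac{G_\la\fl((z-x_m)/s)}{G_\la\fl((z/\theta-x_m)/s)}.$$
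Near $I_m$ it equals $G_\la\fl(y_m)$ times a holomorphic function $1+O(s)$.

Given controls $u=(u_1,\dots,u_n)$, let $w=(w\fl+w_{u_m})(y_m,\la)$ on $I_m$ and
$w=(a_s-\la)\iv$ elsewhere. Let $D_s$ be the matrix (\ref{D}) of the new data,
with $w$ in place of $(a_s-\la)\iv$. It has blocks indexed by $0$ (the old
poles) and $1,\dots,n$. For $\|u\|\le1$ we claim that, in $\cB$,
\begin{equation}\label{blocks}
\begin{gathered}
D_s^{00}=D+o(1),\qquad D_s^{mm'}=O(1)\quad(m\ne m'),\\
sx_m^{1/2}G_\la(x_m)\iv D_s^{mm}=D\fl[w\fl+w_{u_m}]+O(s)\quad(m\ge1).
\end{gathered}
\end{equation}
The first estimate holds because
\begin{equation}\label{toone}
\wt G_\la(a-\la)w\to1\quad\text{in $L^2(I_0\cup\theta I_0)$ and uniformly
elsewhere.}
\end{equation}
For the others we use the following observation. Let $h$ be Lipschitz on $I_m$,
and let $v$ be locally integrable with $v(y)=v_\infty/y+O(y^{-2})$ at infinity.
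Writing $h=h(x_m)+(h-h(x_m))$ and using the symmetry of $I_m$, we get
\begin{equation}\label{pv}
s\iv\int_{I_m}h(x)v(y_m)\,dx=
\begin{cases}O(1)&\text{always},\\
h(x_m)\int v\,dy+o(1)&\text{if }v_\infty=0.\end{cases}
\end{equation}
This bounds the off-diagonal blocks. In $D_s^{mm}$, freeze the smooth factor of
the integrand at $x_m$. The error is $O(1)$ by (\ref{pv}) with
$v=yG_\la\fl(w\fl+w_{u_m})k_j\fl k_k\fl$. The integral outside $I_m$ and the
tails of the model integral are also $O(1)$. This proves (\ref{blocks}) in the
supremum norm. The controls enter affinely, with coefficients which are
holomorphic near $\ovl{\Omega_1}\setminus\Delta$ and obey the same estimates.
Hence (\ref{blocks}) holds in $\cB$ and may be differentiated in $u$.

\medskip
\emph{Step 3: an exact null vector.} Put $\hat z_m=x_m-is$. Let
$\xi_m(\la)=\xi_m/G_\la(\hat z_m)$ if $\sigma_+\ne\emptyset$, and
$\xi_m(\la)=\xi_m$ otherwise. Consider the system
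\begin{equation}\label{system}
(D_sr)^0=0,\qquad \frac{sx_m^{1/2}}{G_\la(x_m)}(D_sr)^m=\xi_m(\la)\Phi_m\one,
\qquad\one^tr^m=\xi_m(\la)
\end{equation}
for $r=(r^0,\dots,r^n)$ and $\Phi=(\Phi_1,\dots,\Phi_n)$. By (\ref{blocks}) and
Lemma \ref{base}, its matrix differs by $O(s+\|u\|)$ from a bounded block
triangular matrix whose diagonal blocks have bounded inverses over $\cB$. So for
small $s$ and $u$ it has a unique solution, with
$$r^0=O(1),\qquad r^m=\xi_m(\la)r_\la\fl+O(s+\|u\|),\qquad\|\Phi(0)\|\le C_1s.$$
The constant $C_1$ refers to $u=0$ and hence does not depend on $\eta$.
Differentiate the middle equation in $u$ and multiply it by $(r_\la\fl)^t$. This
gives
$$\Phi_m(u+u')=\Phi_m(u)+\cL u_m'+O\big((s+\|u\|+\|u'\|)\|u'\|\big).$$

Start with $u=0$ and repeatedly add the controls of Lemma \ref{control} which
solve $\cL u'_m=-\Phi_m(u)$. For small $s$ each step at least halves
$\|\Phi\|=\max\|\Phi_m\|$. The series converges to controls $u$ with
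$\Phi(u)=0$. We fix them and call the solution $r_\la$. Thus
\begin{equation}\label{exact}
\begin{gathered}
D_s(\la)r_\la\equiv0,\qquad r_\la^m=\xi_m(\la)r_\la\fl+O(s),\\
\|u\|=O(s),\qquad\cost(u_m)\le2C_1\eta s.
\end{gathered}
\end{equation}
We take $s$ so small that $s+\|u\|\le\ell$. If $n=1$, the uniqueness in
(\ref{system}) shows that $\ker D_s(\la)$ is one-dimensional.

\medskip
\emph{Step 4: the operator $B$.} Let $S$ and $\delta$ be given, and let $\pi_S$
be the monic polynomial with simple zeros at $S$. Let $k(x)$ be the column of
all basis functions, old and new. They are linearly independent on $x_1+sY_0$.
So we can choose points there at which the vectors $k(x)$ form a basis, with
$r_\la\ne0$ at the first point for all $\la\in S$. Let $Y$ be a union of very
short intervals about these points, the first much longer than the others. Then
$$D_Y(\la)=\int_YG_\la\wt G_\la\,kk^t\,d\mu$$
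is invertible and $r_\la^tD_Y(\la)r_\la\ne0$, for $\la\in S$. Add
$t\pi_S(\la)\chi_Y$ to $w$, where $t>0$ is small and $\|t\pi_S\|\le s$. The
matrix becomes $D_*=D_s+t\pi_SD_Y$. Its determinant is a polynomial in $t$ whose
leading coefficient does not vanish identically. So for small $t$ we have
$\det D_*\not\equiv0$, while for $\la\in S$
\begin{equation}\label{sample}
D_*(\la)r_\la=0,\qquad
\alpha:=r_\la^tD_*'(\la)r_\la=t\pi_S'(\la)\,r_\la^tD_Y(\la)r_\la,\qquad
0<|\alpha|<\delta.
\end{equation}

On each $I_m$ we now have $w(x,\la)=\int(\zeta-\la)\iv d\varpi_x(\zeta)$ for
$\la\in\Omega_0\setminus\ovl\Delta$, with probability measures $\varpi_x$. For
$y_m\in Y_0$ this is Lemma \ref{sweep}, and the mass moved away from
$\vartheta(y_m)$ is $O(\ell)$. On the $Y_j$, $j\ge1$, it holds because the
$\nu_j$ are nonnegative and small. Elsewhere $\varpi_x$ is the point mass at
$a_s(x)$.

Cut the $I_m$ into small cells and divide each cell in the proportions given by
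a discretization of $\varpi_x$. This is the usual construction for Young
measures. It gives step functions $\wt a=\wt a_N$, equal to $a_s$ outside the
$I_m$ and near $\operatorname{supp}b_s$, such that on the $I_m$
$$F(\wt a_N)\to\int F\,d\varpi_x\quad\text{weak$^*$ as }N\to\infty$$
for every continuous $F$. On the $I_m$ the values of $\wt a$ lie in
$\partial\Omega_2\cup\partial\Omega_0\cup\partial\Delta\cup\{e\}$, and those in
$\partial\Delta$ are taken only where $y_m\in\bigcup_{j\ge1}Y_j$. Moreover
$|\wt a-\vartheta(y_m)|\le s$, except for $y_m$ in a subset of $[-2,1]$ of
measure $O(\ell)$.

Let $B$ be the operator with the data $\wt a$, $b_s$ and the poles of Step 2.
For small $\ell$ it lies in $\cA$ and satisfies (a). Any sequence of such
operators with $\ell,s\to0$ is an insertion into $A$ over
$\ovl{\Omega_2}\cup\{e\}$. To see this, take as one piece the exceptional sets
together with the new intervals in $\theta I_0$. On it $B$ is asymptotically a
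multiplication operator. Take as further pieces what remains of the intervals
$|x-x_m|<\sqrt s$. On these $B$ is asymptotically a rescaled copy of $A\fl$, to
which Lemma \ref{loop} applies. The term $\cC_+(b_s-b)$ has norm $O(\ell)$. All
other couplings between the pieces come from fixed compact operators, before or
after rescaling, and tend to zero. By Lemma \ref{stable}, $B\in\cN$ as soon as
$\ell$ and $s$ are below a threshold which does not depend on the other choices.

Put $M_B=\wt a+\cC_+b_s$ and
$$f_\la=\frac{G_\la\wt G_\la r_\la}{\wt a-\la},\qquad
g_\la=(M_B^t-\la)\iv r_\la.$$
By (\ref{Minv}) these are bounded on $\Lambda$ independently of $S,\delta,t,N$.
As $N\to\infty$, the matrix (\ref{D}) of $B$ tends to $D_*$ uniformly on
$\Lambda$. Let $\la\in S$. By (\ref{Af}), $(B-\la)f_\la\to0$ and
$(B^t-\la)g_\la\to0$. By (\ref{Ainv}), the resolvent of $B$ stays bounded on a
small circle about $\la$. Let $E$ be the idempotent for this circle. Cauchy's
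formula gives $f_\la-Ef_\la\to0$ and $g_\la-E^tg_\la\to0$. In case (II), $\la$
is a simple zero of $\det D_*$ by (\ref{sample}). Hurwitz's theorem and
(\ref{idem}) then give $\alpha E-f_\la\otimes g_\la\to0$. This proves (c).

\medskip
\emph{Step 5: comparison with the resolvent of $A$.} It remains to prove (b).
Call a quantity \emph{negligible} if it can be made arbitrarily small,
uniformly for $\la\in\Gamma$, by choosing $\ell,\eta,s$ in this order and then
$N$, where only $N$ may depend on $S$, $\delta$ and $t$.

Let $\hat r_\la=\hat r_\la^0+\sum_m\xi_m(\la)k_{\hat z_m}$, where the
combination $\hat r_\la^0$ of the old $k_j$ is determined by
\begin{equation}\label{rhat}
\frac{G_\la(z_j)}{\gamma_j}(\hat r_\la^0)_j
+\int\frac{G_\la k_j\hat r_\la}{a-\la}\,d\mu=0\quad\text{for all }j.
\end{equation}
Put $\hat f_\la=G_\la\hat r_\la/(a-\la)$ and $\hat g_\la=(M^t-\la)\iv\hat r_\la$.
By (\ref{Mk}),
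\begin{equation}\label{fhat}
(A-\la)\hat f_\la=\sum_m\xi_m(\la)G_\la(\hat z_m)k_{\hat z_m},\qquad
(A^t-\la)\hat g_\la=\sum_m\xi_m(\la)k_{\hat z_m}.
\end{equation}
Note that $k_{\hat z_m}=s\iv(y_m+i)\iv$. By (\ref{exact}) and the last equation
in (\ref{system}), the block $r_\la^m$ contributes to the function $r_\la$ the
term
\begin{equation}\label{rm}
\xi_m(\la)s\iv r_\la\fl(y_m)+O\big((1+y_m^2)\iv\big).
\end{equation}
Outside $I_m$ this is $\xi_m(\la)k_{\hat z_m}+O(s(1+x)^{-2})$.

Let $h$ range over a set which is bounded in $\cH$, in $L^\infty(\theta I_0)$ and
in the Lipschitz norm on the $I_m$. From (\ref{toone}), (\ref{pv}) and
(\ref{rm}) we obtain, as $s\to0$,
\begin{multline}\label{test}
\int h\Big(\wt G_\la(a-\la)w\,(r_\la-r_\la^0)-(\hat r_\la-\hat r_\la^0)\Big)d\mu\\
=\epsilon\fl(\la)\sum_m\xi_m(\la)h(x_m)x_m^{-1/2}+o(1),
\end{multline}
which is negligible. The controls and the term $t\pi_S\chi_Y$ contribute only
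$O(s)$ here. Take $h=G_\la k_j/(a-\la)$ and compare (\ref{rhat}) with the first
equation in (\ref{system}). It follows that $D(\la)(r_\la^0-\hat r_\la^0)$ is
negligible, and hence so is $r_\la^0-\hat r_\la^0$.

\medskip
\emph{Step 6: the vectors $f_\la$.} Let $\sigma_+\ne\emptyset$. Outside the
$I_m$, the norm of $f_\la-\hat f_\la$ is negligible by Step 5. On $I_m$ put
$$v_\la=\frac{\xi_m}s\Big(\frac{G_\la\fl(y_m)r_\la\fl(y_m)}{\wt a-\la}
-\frac1{(c-\la)(y_m+i)}\Big)
=O\Big(\frac{1+|G_\la\fl(y_m)|}{s(1+y_m^2)}\Big).$$
Use (\ref{rm}), the form of $\wt G_\la$ near $I_m$, and
$G_\la(x)/G_\la(\hat z_m)=1+O(s|y_m+i|)$. They give
$$f_\la-\hat f_\la=v_\la+\frac{G_\la(r_\la^0-\hat r_\la^0)}{c-\la}
+O\Big(\frac{1+|G_\la\fl(y_m)|}{1+|y_m|}\Big)\quad\text{on }I_m.$$
The last term has norm $O(\sqrt s)$. For fixed $x$, the function $v_\la(x)$ is
holomorphic inside $\Gamma_+$, except for a pole at $\zeta=\wt a(x)$ when this
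point lies on $\partial\Delta_+$. The residue has modulus
$s\iv|\xi_mG_\zeta\fl(y_m)r_\zeta\fl(y_m)|$. Hence, for $p$ holomorphic on and
inside $\Gamma_+$ with $|p|\le1$,
$$\limsup_{N\to\infty}\Big\|\oint_{\Gamma_+}p\,v_\la\,d\la\Big\|^2
\le C_2s\iv\cost(u_m)\le2C_1C_2\eta,$$
with a fixed constant $C_2$. So $\oint_{\Gamma_+}p\,(f_\la-\hat f_\la)\,d\la$ is
negligible. By (\ref{fhat}),
$$-\frac1{2\pi i}\oint_{\Gamma_+}p\,\hat f_\la\,d\la
=p(A)E_+\sum_m\xi_mk_{\hat z_m},$$
which tends to the first vector in (\ref{targets}). This proves (b) for $f$.

\medskip
\emph{Step 7: the vectors $g_\la$.} Let $\sigma_-\ne\emptyset$. We may assume
that $\xi_m(\la)=\xi_m$. In case (II) this amounts to multiplying $r_\la$ by the
scalar $G_\la(\hat z_1)$, which can be absorbed into $\varrho$. For $p$
holomorphic on and inside $\Gamma_-$ put $g(p)=\oint_{\Gamma_-}p\,g_\la\,d\la$,
and define $\hat g(p)$ likewise. By (\ref{fhat}), $-\hat g(p)/2\pi i$ tends to
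the second vector in (\ref{targets}), and it is uniformly bounded for $|p|\le1$.
We compare $g(p)$ and $\hat g(p)$ on three sets.

Outside $\operatorname{supp}b_s$ we have $g_\la=r_\la/(\wt a-\la)$ and
$\hat g_\la=\hat r_\la/(a-\la)$. The argument of Step 6 applies with all the
factors $G_\la,\wt G_\la,G_\la\fl$ deleted, and with the part of the cost which
belongs to $\partial\Delta_-$. So $g(p)-\hat g(p)$ is negligible there,
uniformly for $|p|\le1$.

Next let $v$ be a unit vector supported in $X$, and put
$h=(M-\la)\iv(v/\wt G_\la)$. These functions are admissible in (\ref{test}). By
(\ref{Minv}),
$$(g_\la,v)=\int h\,\wt G_\la\,\frac{a-\la}{\wt a-\la}\,r_\la\,d\mu.$$
As $N\to\infty$ we may replace $(\wt a-\la)\iv$ by $w$, uniformly in $v$. By
Step 5 and (\ref{toone}) the result differs negligibly from
$(\hat r_\la,h)=(\hat g_\la,v/\wt G_\la)$. Since $\wt G_\la\to1$ uniformly on
$X$, the norm of $g_\la-\hat g_\la$ on $X$ is negligible.

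Finally let $\chi$ be the characteristic function of
$\operatorname{supp}b_s\setminus X$, a set of measure $O(s)$. Then
$\chi\hat g(p)\to0$. From $(M_B^t-\la)g_\la=r_\la$ we get
$$\chi g((\la-e)p)=\chi(M_B^t-e)g(p)-\chi\oint_{\Gamma_-}p\,r_\la\,d\la.$$
The last term has norm $O(\sqrt s)$ by (\ref{rm}), because $r_\la\fl$ is
holomorphic in $\Omega_1$. Also $\|\chi(M_B^t-e)\|=O(\ell)$, and $e$ lies
outside $\Gamma_-$. By the two preceding paragraphs, $\|(1-\chi)g(p)\|$ is at
most a fixed constant plus a negligible term, for $|p|\le1$. So the finite
number $m_*=\sup_{|p|\le1}\|\chi g(p)\|$ satisfies
$m_*\le C_3\ell(m_*+1)+O(\sqrt s)$, with a fixed $C_3$. Thus $m_*$ is negligible,
and (b) is proved.
\end{proof}

\section{Operators without invariant subspaces}

Case (I) of Proposition \ref{insert} lets us approximate any vector by
eigenvectors, even if it belongs to the continuous spectrum.

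\begin{lemma}\label{capture}
Let $A\in\cA$, let $W\supset\sigma(A)$ be a domain, and let $\cN$ be a
$W$-neighbourhood of $A$. Let finitely many localized functions $q$, finitely
many vectors, and $\eps>0$ be given. Then there is $B\in\cA\cap\cN$ with
$\sigma(B)\subset W$ such that:
\begin{itemize}
\item[(a)] For each $q$ there is $\wt q$, localized for $B$, with
$\|\wt q(B)-q(A)\|<\eps$ and
$\max_{\sigma(B)}|\wt q|<\max_{\sigma(A)}|q|+\eps$.
\item[(b)] For some spectral idempotent $E$ of $B$ of finite rank, each of the
vectors is within $\eps$ of both $\im E$ and $\im E^t$.
\end{itemize}
\end{lemma}

\begin{proof}
The functions $q$ vanish near all but finitely many points of $\sigma(A)$, and
these points are discrete eigenvalues. Let $Z$ be a union of small closed discs
about them, and let $V=W\setminus Z$. Let $\wt q=q$ in the interior of $Z$ and
$\wt q=0$ on $V$. The conditions in (a) are then of type (N1), or automatic, and
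we add them to $\cN$. We also require that the idempotent of $B$ for $Z$ be
close to the idempotent $E_Z$ of $A$.

Let $v$ be one of the vectors. Take a small disc $V_0\Subset V\setminus\sigma(A)$
and put $V_1=V\setminus\ovl{V_0}$. Apply Proposition \ref{insert} with
$\sigma_+=\sigma(A)\setminus Z$, $\sigma_-=\emptyset$ and $\cF_+=\{v-E_Zv\}$. The
function $f$ is Lipschitz on $\Gamma$, with a constant independent of $S$. So if
$S$ is a fine net in $\Gamma$ and $\delta$ is small, then parts (b) and (c) of
the proposition show that $v$ is close to the image of a spectral idempotent of
$B$ of finite rank. By part (a) the functions $\wt q$ are localized for $B$.

Repeat this for each vector, and then for the transposes with the roles of
$\sigma_\pm$ exchanged. At each repetition include the idempotents already
obtained among the operators $q(A)$.
\end{proof}

We call a $W$-neighbourhood \emph{polynomial} if it is defined by
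$\sigma(B)\subset W$ and by conditions $\|p(B)\|<1$ and
$\|(p(B)-F)|_K\|<\eps$ of types (N1) and (N2), with polynomials $p$.

\begin{proposition}\label{step}
Let $W$ be a domain and $\cN$ a polynomial $W$-neighbourhood of $A\in\cA$.
Suppose that $A$ is $(K_j,\kappa_j)$-linked for $j<n$. For every
finite-dimensional $K_n\ne\{0\}$ there are $\kappa_n>0$ and $B\in\cA\cap\cN$
such that $B$ is $(K_j,\kappa_j)$-linked for all $j\le n$.
\end{proposition}

\begin{proof}
Take a finite $1/100$-net in the unit sphere of $K_n$. By Lemmas \ref{capture}
and \ref{generic} we may assume that all discrete eigenvalues of $A$ are
regular, and that for each $v_0$ in the net, $\ovl{v_0}$ is within $1/100$ of
$\im E$ and of $\im E^t$. Here $E$ belongs to a finite set of eigenvalues. We
enlarge this set so that the linking functions vanish near the rest of the
spectrum.

Apply Proposition \ref{double} to this set, and replace $A$ by $A_R$ with $R$
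large. The new operator lies in $\cN$. It is $(K_j,\kappa_j)$-linked for $j<n$,
by functions carried by the sets $\sigma_\pm$ of the eigenvalues $\la^\pm$. For
$u\in\im E$ the vector $u+U_Ru$ is within $o(1)$ of $\im E_+$. For $u\in\im E^t$
the vector $u-U_Ru$ is within $o(1)$ of $\im E_-^t$. Hence there are finite sets
$\cF_+\subset\im E_+$ and $\cF_-\subset\im E_-^t$, each of which contains, for
every $v_0$ in the net, a vector $u$ with
\begin{equation}\label{net}
\|u\|<3/2,\qquad|(u,v_0)|>9/10.
\end{equation}

Join the points of $\sigma_+\cup\sigma_-$ by a Jordan arc in $W$ which avoids
the rest of $\sigma(A)$. By Mergelyan's theorem, each member of the $j$th linking
family can be approximated on $\sigma_+\cup\sigma_-$ by a polynomial of modulus
less than $\kappa_j$ on the arc. Let $V_1\Subset W$ be a thin connected
neighbourhood of the arc on which these bounds persist, and put
$V_0=W\setminus\ovl{V_1}$. We use these polynomials on $V_1$ and zero on $V_0$.
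This gives families $Q_j$, $j<n$, which link $K_j$ at level $\kappa_j$. Add
these conditions of type (N3), and the condition $\sigma(B)\subset V_0\cup V_1$,
to $\cN$. Apply case (II) of Proposition \ref{insert} with $\eps=1/5$ to obtain
$\Lambda,\Gamma,C$.

Consider the functions $F$ holomorphic on $\Lambda$ with $|F|\le2C$ and
$\max_\Gamma|F|\ge1/(4C)$. They form a compact family, and no product of two of
them vanishes identically. Hence there are a finite set $S\subset\Lambda$ and
$0<\kappa_n\le1$ such that any two of them satisfy
$$\max_S|F_1F_2|\ge4C^2\kappa_n.$$
Take $B$ for this $S$ and a small $\delta$. Let $v,w$ be within $1/4$ of unit
vectors of $K_n$. By (\ref{net}) and Proposition \ref{insert}(b), the functions
$(g_\la,v)$ and $(f_\la,w)$ belong to the compact family. By part (c), for each
$\la\in S$ there is a localized function $q_\la$ with $|q_\la|<\delta$ and
$$\|2C^2q_\la(B)-f_\la\otimes g_\la\|<\delta.$$
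Let $Q_n$ consist of $0$ and the functions $\pm q_\la$, $\pm iq_\la$. For small
$\delta$ we get $\|q(B)\|<1$ and $\max_{Q_n}\Re(q(B)v,w)\ge\kappa_n$. For all
other $v,w$ the quadratic terms in (\ref{link}) are at least $\kappa_n/16$. Thus
$B$ is $(K_n,\kappa_n)$-linked.

It remains to localize $Q_j$ for $j<n$. The point $0$ and the segments of $B$ lie
in $V_0$. So we can perturb $B$ as in Lemma \ref{flat}, with $V=V_1$ and
$K=\sum_{j<n}K_j$, keeping all the above properties. Let $E$ be the idempotent
of that lemma, and redefine each $q\in Q_j$ as zero near $\Sigma(B)\cap V_1$.
Then $q$ becomes localized and $q(B)$ is replaced by $q(B)(I-E)$. For a unit
vector $v_0\in K_j$,
$$\|(I-E)v-v_0\|\le(1+\eps)\|v-v_0\|+\eps.$$
Hence the new family links $K_j$ at level $\kappa_j$ if the $\eps$ of Lemma
\ref{flat} is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K_0\subset K_1\subset\cdots$ be nonzero finite-dimensional subspaces with
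dense union. Take any $A_0\in\cA$ with $\|A_0\|<1$ and any $\eps>0$. Let $W_0$ be
the unit disc, and let $\cN_0$ be defined by $\|B\|<1$ and
$\|(B-A_0)|_{K_0}\|<\eps$. We construct numbers $\kappa_n$, operators
$A_n\in\cA$ which are $(K_j,\kappa_j)$-linked for $1\le j\le n$, decreasing
domains $W_n$, and decreasing polynomial $W_n$-neighbourhoods $\cN_n$ of $A_n$.

Proposition \ref{step} gives $\kappa_n$ and $A_n\in\cN_{n-1}$, with linking
families $Q_{j,n}$. Cover $\sigma(A_n)$ by the interiors of finitely many
disjoint closed Jordan domains in $W_{n-1}$, on which all the members $q$ of
these families are holomorphic with $|q|<1$. Join the domains by arcs in
$W_{n-1}$ to form a continuum with connected complement. Extend each $q$
continuously to the arcs with $|q|<1$. By Mergelyan's theorem there are
polynomials $p_q$, of modulus less than $1$ on a connected neighbourhood
$W_n\subset W_{n-1}$ of the continuum, such that $B=A_n$ satisfies
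\begin{equation}\label{cert}
\|p_q(B)\|<1,\qquad\|(p_q(B)-q(A_n))|_{K_n}\|<\frac1n,\qquad
\|(B-A_n)|_{K_n}\|<\frac1n.
\end{equation}
Let $\cN_n$ consist of those $B\in\cN_{n-1}$ which satisfy (\ref{cert}) and
$\sigma(B)\subset W_n$.

Since $A_m\in\cN_n$ for $m\ge n$, the contractions $A_n$ converge strongly to an
operator $A$. It satisfies (\ref{cert}) for all $n$, with weak inequalities. On
$H^2(\T)$ we have $A_n=T(\phi_n)+H_n$, where $H_n$ is a Hankel operator and the
values of $\phi_n$ lie in $\Sigma(A_n)$. Thus $\|\phi_n\|_\infty\le1$ and
$\|H_n\|\le2$. Passing to weak limits along a subsequence and using Nehari's
theorem, we get $A=T(\phi)+H(\psi)$ with $\phi,\psi\in L^\infty(\T)$.

Suppose that $A$ has a nontrivial closed invariant subspace. Then there are unit
vectors $v,w$ with $(p(A)v,w)=0$ for all polynomials $p$. Choose $j\ge1$ and unit
vectors $v_0,w_0\in K_j$ with $\|v-v_0\|^2+\|w-w_0\|^2<1/64$. By (\ref{link}) and
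(\ref{cert}), for every $n\ge j$ there is $q\in Q_{j,n}$ such that
$$\frac{\kappa_j}{64}<\Re(q(A_n)v,w)\le\|(q(A_n)-p_q(A))v\|
\le\frac1n+2\operatorname{dist}(v,K_n).$$
The right-hand side tends to zero, which is a contradiction.

Finally, $\|(A-A_0)|_{K_0}\|\le\eps$. After scaling, this shows that every member
of $\cA$ lies in the strong closure of the examples. If $\varphi$ is even, then
$T(\varphi)+H(\omega)$ acts on $\cH$ as a multiplication operator plus a Hankel
operator. The first is a strong limit of multiplications by compactly supported
step functions. The second lies in the strong closure of the span of the Hankel
operators of rank one. Hence the sum lies in the strong closure of $\cA$.
\end{proof}

\end{document}
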